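\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sE}{\mathsf E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}

\title{Optimal additive energy of Fuchsian limit sets\\ and explicit spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be the limit set of a convex co-compact hyperbolic surface, of dimension $0<\delta<1$. We prove that at scale $h$ the $k$-fold additive energy of $\Lambda$ is at most
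\[
C_\eps h^{-\max\{k\delta,\,2k\delta-1\}-\eps},
\]
uniformly over its M\"obius images. The exponent is optimal for every $k$ and $\delta$. The case $k=2$ determines the energy exponent introduced by Dyatlov and Zahl. We deduce an explicit essential spectral gap, depending only on $\delta$, for all $\delta<\frac58$. Its size is $\frac18$ at $\delta=\frac12$, and it exceeds the Patterson--Sullivan gap by at least $\frac29\delta^2$ for $\delta\le\frac12$.

The proof involves an exchange of endpoints resembling that used by Iosevich and Yavicoli for distance sets. Here the endpoints are those of a hyperbolic geodesic: a center of stereographic projection and a projected point. If the optimal bound fails, Shmerkin's inverse theorem shows that few centers can be extremal. Near equality in a two-scale inequality forces many projected points to be extremal, and the group turns these points into centers.
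\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much additive structure can the limit set of a Fuchsian group have? Let $G=\mathrm{PSL}_2(\R)$ act on the upper half-plane $\mathbb H^2$ and on $\R\cup\{\infty\}$. Throughout, $\Gamma\subset G$ is a discrete, torsion-free, non-elementary group which acts cocompactly on the convex hull of its limit set $\Lambda$, and $M=\Gamma\backslash\mathbb H^2$ is not compact. Thus $M$ is a convex co-compact hyperbolic surface, and $\delta=\dim_{\mathrm H}\Lambda$ lies in $(0,1)$.

A cell of length $h$ is an interval $[jh,(j+1)h)$ with $j\in\Z$. For a bounded set $A\subset\R$, let $[A]_h$ be the set of indices $j$ whose cells meet $A$. For $\bx\in\R^{2k}$ write
\[
\Sigma\bx=x_1+\dots+x_k-x_{k+1}-\dots-x_{2k}.
\]
The $k$-fold additive energy of $A$ at scale $h$ is
\[
E_k(A,h)=\#\{\mathbf j\in[A]_h^{2k}:\Sigma\mathbf j=0\}.
\]
Suppose that $A\subset[0,1]$ meets about $h^{-\delta}$ cells. The diagonal solutions and the Cauchy--Schwarz inequality show that
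\begin{equation}\label{eq:lower}
E_k(A,h)\gtrsim h^{-\max\{k\delta,\,2k\delta-1\}}.
\end{equation}

Dyatlov and Zahl \cite{DZ} related the location of the resonances of $M$ to bounds
\[
E_2(A,h)\lesssim h^{-3\delta+\beta_E}
\]
which hold uniformly for bounded pieces $A$ of the stereographic projections of $\Lambda$ centered at points of $\Lambda$. They proved such a bound with some $\beta_E>0$. By \eqref{eq:lower}, $\beta_E$ cannot exceed $\min\{\delta,1-\delta\}$. Their work raises the problem of whether limit sets reach this value; see also Dyatlov's survey \cite[\S5]{D}. We show that they always do, up to an arbitrarily small loss in the exponent.

\begin{theorem}[Optimal additive energy]\label{thm:main}
For every integer $k\ge2$ and every $\eps>0$ there is $C=C(\Gamma,k,\eps)$ such that
\[
E_k(g\Lambda\cap[0,1],h)\le Ch^{-\max\{k\delta,\,2k\delta-1\}-\eps}
\qquad\text{for all }g\in G,\ 0<h\le1.
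\]
In particular, every $\beta_E<\min\{\delta,1-\delta\}$ is admissible.
\end{theorem}

\begin{corollary}[Fourier moments]\label{cor:moments}
Suppose that $\infty\notin\Lambda$, and let $\mu$ be a Patterson--Sullivan measure on $\Lambda$. For all integers $k\ge2$, all $\eps>0$ and all $R\ge1$,
\[
\int_{-R}^R|\widehat\mu(\xi)|^{2k}\,d\xi\lesssim_\eps R^{\max\{1-k\delta,0\}+\eps}.
\]
\end{corollary}

The resonances of $M$ are the poles of the meromorphic continuation of $(\Delta_M-s(1-s))^{-1}$, where $\Delta_M$ is the nonnegative Laplacian; see \cite{Bor}. We say that $M$ has an essential spectral gap of size $\beta$ if, for each $\eps>0$, only finitely many resonances satisfy $\operatorname{Re}s\ge\frac12-\beta+\eps$. Put
\begin{equation}\label{eq:beta}
t_k=\min\{k\delta,1\},\qquad
\beta_{k,l}=\frac12-\delta+\frac{t_k+t_l-1}{2kl}.
\end{equation}

\begin{theorem}[Explicit spectral gaps]\label{thm:gap}
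Let $k,l\ge2$ be integers with $\beta_{k,l}>0$. Then $M$ has an essential spectral gap of size $\beta_{k,l}$. In particular, it has gaps of the following sizes.
\begin{enumerate}[label=(\alph*)]
\item $\frac58-\delta$, if $\frac12\le\delta<\frac58$.
\item $\frac38-\frac\delta2$, if $\frac14\le\delta\le\frac12$.
\item $\frac12-\delta+\frac29\delta^2$, if $0<\delta\le\frac12$.
\item $\frac12(1-\delta)^2$, if $\frac1\delta$ is an integer.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are the case $k=l=2$. Parts (c) and (d) follow from $k=l=\lceil\frac1\delta\rceil$, since this integer is at most $\frac3{2\delta}$ when $\delta\le\frac12$. Table~\ref{tab} compares these bounds with the earlier general results known to us.

\begin{table}[htbp]
\centering
\caption{Bounds valid for every convex co-compact surface. The positive quantity $\eps_0(\delta)$ is not explicit in \cite{BD1}.}\label{tab}
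\begin{tabular}{@{}lll@{}}
\toprule
Quantity & Earlier bound & This paper\\
\midrule
Energy exponent $\beta_E$ & some positive number \cite{DZ,BD1} & $\min\{\delta,1-\delta\}-\eps$\\[3pt]
Gap, $\delta<\frac12$ & $\frac12-\delta+\eps_0(\delta)$ \cite{BD1} & $\frac12-\delta+\frac29\delta^2$\\[3pt]
Gap, $\delta=\frac12$ & $\eps_0(\frac12)$ \cite{BD1} & $\frac18$\\[3pt]
Gap, $\frac12<\delta<\frac58$ & positive, depending on $M$ \cite{BD2} & $\frac58-\delta$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Previous work and the results we use}

The theory of Patterson and Sullivan \cite{P,Su} gives the gap $\frac12-\delta$ for $\delta<\frac12$. Naud \cite{N} improved it by an amount depending on the surface. Dyatlov and Zahl \cite{DZ} reduced the question to a fractal uncertainty principle and obtained the gap
\[
\frac38\Bigl(\frac12-\delta\Bigr)+\frac{\beta_E}{16}.
\]
Their value of $\beta_E$ depends on the Ahlfors regularity constant of $\Lambda$, a dependence later improved by Cladek and Tao \cite{CT}. Inserting Theorem~\ref{thm:main} into their formula gives $\frac1{32}$ at $\delta=\frac12$, and a positive gap for $\delta<\frac47$. Theorem~\ref{thm:gap} is stronger because it uses the energy estimate in both variables and at two ranges of scales.

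Bourgain and Dyatlov \cite{BD1} proved Fourier decay for $\mu$ with an exponent depending only on $\delta$. This makes both $\beta_E$ and the improvement over $\frac12-\delta$ independent of the surface. It also implies Corollary~\ref{cor:moments} for sufficiently large $k$. In \cite{BD2} they proved that every $M$ has a positive gap, of size depending on $M$. Jakobson and Naud \cite{JN} conjecture that the true size is $\frac12(1-\delta)$.

For sums of nonlinear Cantor sets, the expected Hausdorff dimension is known from work of Moreira \cite{Mo} and of Hochman and Shmerkin \cite{HS}. An energy bound asks for more, since a very small part of a set may carry most of the solutions. Energy bounds for convolutions of self-similar measures were obtained by Nazarov, Peres and Shmerkin \cite{NPS} and by Shmerkin \cite{Sh}. From them we take the use of submultiplicativity. Section~\ref{sec:flat} follows the strategy of the flattening theorem in \cite{Sh}.

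Two substantial results are used without proof: Shmerkin's inverse theorem and the criterion of Dyatlov and Zahl. They are stated as Theorems~\ref{thm:inverse} and~\ref{thm:DZ}.

\subsection{The mechanism of the proof}

Iosevich and Yavicoli \cite{IY} study a distance $|x-y|$ by following the information carried by the pin $x$ and by the source $y$. They use each estimate again with the two roles exchanged. They then exclude the case of equality, by showing that it produces many pins sharing one source set. We use none of their theorems, but our argument has a similar outline.

For a M\"obius image $g\Lambda$, call $g^{-1}(\infty)$ the center. It plays the part of the pin, and the points of $\Lambda$ are the sources. Magnifying $g\Lambda$ about a source means travelling along the geodesic from the center to that source. Modulo $\Gamma$, the geodesic eventually stays in a compact set. The magnified set is therefore $\Lambda$ again, seen from a new center. Discreteness implies that separated sources produce separated centers. In this way information about one endpoint becomes information about the other. In symbolic terms this is the reversal of words, which Bourgain and Dyatlov \cite{BD1} used to control the distribution of derivatives.

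Let $h^{-\theta}$ be the growth rate of the largest energy among all M\"obius images, and suppose that $\theta$ is too large. Call an image extremal if its energy nearly attains this rate. A small motion of the center displaces the coarse pieces of the set relative to one another, while their fine structure hardly changes. Averaging over the center thus acts as a convolution, which lowers the energy. Part~\ref{part:one} concludes that few centers are extremal.

On the other hand, an extremal image gives near equality in the inequality comparing two scales. Many of its sources must then have extremal magnifications. After the exchange of endpoints, these become more extremal centers than Part~\ref{part:one} allows.

\section{Preliminaries}

Fix $k\ge2$. Implicit constants may depend on $\Gamma$, on $k$ and on other fixed parameters. They never depend on $g\in G$ or on a scale. A dyadic scale is a number $2^{-n}$ with $n\ge0$ an integer, and $A(r)$ is the closed $r$-neighborhood of $A$.

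\subsection{Counting approximate solutions}

If $Z=[A]_r$, then
\[
E_k(A,r)=\|1_Z^{*k}\|_2^2=\int_0^1|\widehat{1_Z}|^{2k}.
\]
Hence $E_k(A,r)$ is monotone in $A$, and its $2k$-th root is subadditive under unions.

\begin{lemma}[Mixed counts]\label{lem:count}
Let $K\ge1$. For $1\le i\le2k$, let $A_i$ be bounded, and let $P_i\subset A_i(Kr)$ have at most $K$ points in any interval of length $r$. For every $c\in\R$,
\[
\#\{\bx\in P_1\times\dots\times P_{2k}:|\Sigma\bx-c|\le Kr\}
\lesssim_K\prod_{i=1}^{2k}E_k(A_i,r)^{\frac1{2k}}.
\]
\end{lemma}

\begin{proof}
Assign to $x\in P_i$ an index $j\in Z_i=[A_i]_r$ with $|x-jr|\lesssim_Kr$. Each index is used $O_K(1)$ times. For a counted tuple, the integer $\Sigma\mathbf j$ has $O_K(1)$ possible values. Each value is attained at most $\int_0^1\prod_i|\widehat{1_{Z_i}}|$ times. Now apply H\"older's inequality.
\end{proof}

Consequently $E_k(A,r)$ changes by a bounded factor when $A$ is translated, dilated by a factor comparable to one, or replaced by $A(Kr)$. The same is true when $r$ is replaced by a comparable scale.

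\subsection{M\"obius images of the limit set}

We need three standard facts; see \cite{Su,Bor}. First, the convex hull of $\Lambda$ is compact modulo $\Gamma$. Second, the Patterson--Sullivan measure is Ahlfors $\delta$-regular, so $\Lambda$ is covered by $O(r^{-\delta})$ arcs of chordal length $r$. Third, the translation lengths of nontrivial elements of $\Gamma$ are bounded below. The last fact implies
\begin{equation}\label{eq:discrete}
\sup_{z\in\mathbb H^2}\#\{\gamma\in\Gamma:d(z,\gamma z)\le R\}<\infty
\qquad\text{for every }R.
\end{equation}

\begin{lemma}[Return to a compact set]\label{lem:compact}
There is a compact set $\mathcal K\subset G$ with the following property. If $g\Lambda$ contains $0$ and a point outside $(-1,1)$, then $g\gamma\in\mathcal K$ for some $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
The geodesic joining these two points passes within a bounded distance of $\ii$. Thus $g^{-1}\ii$ lies within a bounded distance of the convex hull of $\Lambda$. By cocompactness, $d(\gamma^{-1}g^{-1}\ii,\ii)\le R_0$ for some $\gamma\in\Gamma$, with $R_0$ fixed. Take $\mathcal K=\{\kappa\in G:d(\kappa^{-1}\ii,\ii)\le R_0\}$.
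\end{proof}

\begin{lemma}[Uniform covering]\label{lem:cover}
For every $g\in G$, every bounded interval $I$ and every $0<r\le|I|$,
\[
\#[g\Lambda\cap I]_r\lesssim(|I|/r)^\delta.
\]
\end{lemma}

\begin{proof}
We may assume that $I$ is closed and that $g\Lambda\cap I$ has diameter greater than $r$. Send its smallest and largest points to $0$ and $1$ by an affine map. By Lemma~\ref{lem:compact}, the image is $\kappa\Lambda\cap[0,1]$ for some $\kappa\in\mathcal K$. The elements of $\mathcal K$ are uniformly Lipschitz in the chordal metric, so the covering bound for $\Lambda$ applies.
\end{proof}

\subsection{The growth exponent}

For dyadic $r$ define
\[
\sE(r)=\max_{g\in G}E_k(g\Lambda\cap[0,1],r).
\]
Increasing affine maps belong to $G$. Hence, for dyadic $\rho\le r$ and any interval $I$ of length at most $Kr$,
\begin{equation}\label{eq:window}
E_k(g\Lambda\cap I,\rho)\lesssim_K\sE(\rho/r).
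\end{equation}

\begin{lemma}[Two scales]\label{lem:two}
Let $h,\rho$ be dyadic and $A=g\Lambda\cap[0,1]$. Let $\mathcal T$ consist of the tuples $(I_1,\dots,I_{2k})$ of $h$-cells meeting $A$ whose left endpoints satisfy $|\Sigma\bx|\le kh$. Then $\#\mathcal T\lesssim\sE(h)$ and
\begin{equation}\label{eq:two}
E_k(A,h\rho)\le\sum_{\mathcal T}\prod_{i=1}^{2k}E_k(A\cap I_i,h\rho)^{\frac1{2k}},
\qquad E_k(A\cap I_i,h\rho)\le\sE(\rho).
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:count} bounds $\#\mathcal T$. Every solution at scale $h\rho$ lies in a tuple of $\mathcal T$, and H\"older's inequality bounds the number of solutions in each tuple. The last assertion follows by magnifying $I_i$.
\end{proof}

In particular $\sE(h\rho)\lesssim\sE(h)\sE(\rho)$. Fekete's lemma provides $\theta\ge0$ such that
\begin{equation}\label{eq:theta}
r^{-\theta}\lesssim\sE(r)\lesssim_\eps r^{-\theta-\eps}
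\qquad\text{for all dyadic $r$ and all $\eps>0$}.
\end{equation}
To prove Theorem~\ref{thm:main}, it suffices to show that $\theta\le\max\{k\delta,2k\delta-1\}$. In Sections~\ref{sec:flat}--\ref{sec:exchange} we assume instead that
\begin{equation}\label{eq:H}
\theta>k\delta\qquad\text{and}\qquad\theta>2k\delta-1.
\end{equation}

\part{The estimate at the center}\label{part:one}

\section{Convolution lowers the extremal energy}\label{sec:flat}

The second inequality in \eqref{eq:H} says that the sums carrying the extremal energy are sparse at almost every scale. A function with this property cannot keep its $\ell^2$ norm under convolution with a diffuse measure. The tool that expresses this is the following part of \cite[Theorem~2.1]{Sh}, in the case $q=2$.

\begin{theorem}[Shmerkin]\label{thm:inverse}
For every $\eta>0$ and $D_0\ge2$ there are an integer $D\ge D_0$ and $\eps'>0$ such that the following holds for all large $L$, with $m=LD$. Let $F,\nu$ be probability measures on $\Z\cap[0,2^{m-1})$ with
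\[
\|\nu*F\|_2\ge2^{-\eps'm}\|F\|_2.
\]
There are a set $Z\subset\operatorname{supp}F$ and a block $J_0\supset\operatorname{supp}F$ of $2^m$ consecutive integers with these properties. Form a tree of depth $L$ by dividing $J_0$, and then each resulting block, into $2^D$ equal blocks.
\begin{enumerate}[label=(\alph*)]
\item $\|F1_Z\|_2\ge2^{-\eta m}\|F\|_2$, and $F(j)\le2F(j')$ for $j,j'\in Z$.
\item For $0\le v<L$, all blocks of level $v$ meeting $Z$ have the same number $R_v$ of children meeting $Z$.
\item The set $\mathcal S=\{v:R_v\ge2^{(1-\eta)D}\}$ satisfies $D\,\#\mathcal S\ge\log_2\|\nu\|_2^{-2}-\eta m$.
\end{enumerate}
\end{theorem}

We have multiplied the supports in the original statement by $2^m$. The choice of $J_0$ replaces the translation made there. The normalization of $F$ plays no role.

\begin{proposition}[Flattening]\label{prop:flat}
Fix $0<\sigma\le1$ and $K\ge1$. There is $\eps_1>0$ such that the following holds for all sufficiently small dyadic $\ell$ and all $g\in G$. Put $A=g\Lambda\cap[0,1]$ and $F=1_{[A]_\ell}^{*k}$. If $\nu$ is a probability measure on $\Z\cap[-K/\ell,K/\ell]$ with $\max_j\nu(j)\le\ell^\sigma$, then
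\[
\|\nu*F\|_2^2\le\ell^{-\theta+\eps_1}.
\]
\end{proposition}

\begin{proof}
Put $\tau=\frac12(\theta-2k\delta+1)>0$ and $\eta=\frac{\tau\sigma}{20}$. Since $\theta\le(2k-1)\delta$, we have $\tau<\frac12$. Let $C$ be the constant in \eqref{eq:children} below, which is independent of $D$. By \eqref{eq:theta} we can choose $D_0$ so that every $D\ge D_0$ satisfies
\begin{equation}\label{eq:D}
2C\le2^{\eta D},\qquad 2C\,\sE(2^{-D})\le2^{(\theta+\eta)D},\qquad\tau\sigma D\ge16.
\end{equation}
Take $D,\eps'$ from Theorem~\ref{thm:inverse}, and put $\eps_1=\min\{\eps',\eta\}$.

Suppose that the conclusion fails. For small $\ell$ we have $\|F\|_2^2\le\sE(\ell)\le\ell^{-\theta-\eps_1}$. Therefore
\[
\|\nu*F\|_2\ge\ell^{\eps_1}\|F\|_2,\qquad\|F\|_2^2\ge\ell^{-\theta+\eta}.
\]
Translate $\nu$ to the nonnegative integers, and let $m=LD$ be the least multiple of $D$ with $2^m\ge8(k+K)/\ell$. Theorem~\ref{thm:inverse} applies. For small $\ell$ it gives
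\begin{equation}\label{eq:large}
\|F1_Z\|_2^2\gtrsim_D2^{(\theta-3\eta)m},\qquad\#\mathcal S\ge\frac{\sigma L}2.
\end{equation}

We next attach a weight to each block. A block $J$ of level $v$ contains $\lambda_v=2^{(L-v)D}$ integers. Put
\[
W(J)=\#\bigl\{\mathbf j\in[A]_{\ell\lambda_v}^k:
\operatorname{dist}(\lambda_v(j_1+\dots+j_k),J)\le2k\lambda_v\bigr\}.
\]
Then $W(J_0)\le1$, and $W(\{j\})\ge F(j)$ at the leaves. We claim that the children $J'$ of $J$ satisfy
\begin{equation}\label{eq:children}
\sum_{J'}W(J')\le C2^{k\delta D}W(J),\qquad
\sum_{J'}W(J')^2\le C\,\sE(2^{-D})W(J)^2.
\end{equation}
Indeed, if a tuple of cells is counted by $W(J')$, then the tuple of parent cells is counted by $W(J)$, because $k\lambda_v+2k\lambda_{v+1}\le2k\lambda_v$. Fix a tuple of parent cells, and let $Z_1,\dots,Z_k$ index their subcells meeting $A$. Its contribution to $W(J')$ is a sum of $O(k)$ consecutive values of $1_{Z_1}*\dots*1_{Z_k}$. Each value is used for $O(k)$ children $J'$. The convolution has $\ell^1$ norm $O(2^{k\delta D})$ by Lemma~\ref{lem:cover}. Its $\ell^2$ norm is at most $\sE(2^{-D})^{1/2}$ by H\"older's inequality. Summing over the parent tuples with the triangle inequality proves \eqref{eq:children}.

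Call $J'$ heavy if $W(J')>2^{(k\delta-1+\tau)D}W(J)$, and light otherwise. The first inequality in \eqref{eq:children} implies
\begin{equation}\label{eq:heavy}
\#\{J'\text{ heavy}\}\le C2^{(1-\tau)D},\qquad
\sum_{J'\text{ light}}W(J')^2\le C2^{(\theta-\tau)D}W(J)^2.
\end{equation}
The pattern of a leaf $j\in Z$ is the set $\mathcal H$ of levels $v\in\mathcal S$ at which the path to $j$ passes to a heavy child. There are at most $2^L$ patterns.

Suppose first that $\#\mathcal H\ge\frac12\#\mathcal S$. By \eqref{eq:heavy} and \eqref{eq:D}, the number of leaves of $Z$ with this pattern is at most
\[
\#Z\prod_{v\in\mathcal H}\frac{C2^{(1-\tau)D}}{R_v}
\le\#Z\,2^{-(\tau-2\eta)D\sigma L/4}\le4^{-L}\#Z.
\]
For $L\ge3$, all these patterns together contain at most one eighth of $Z$. By property (a), they carry at most half of $\|F1_Z\|_2^2$.

Each remaining pattern prescribes a light child at $\frac{\sigma L}4$ or more levels. Sum $W^2$ down the tree, using \eqref{eq:heavy} at those levels and \eqref{eq:children} at the others. The factors $2$ in \eqref{eq:D} absorb the number of patterns. We obtain
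\[
\frac12\|F1_Z\|_2^2\le2^{(\theta+\eta)m}\,2^{-\tau\sigma m/4}=2^{(\theta-4\eta)m}.
\]
This contradicts \eqref{eq:large} when $\ell$ is small.
\end{proof}

\section{Moving the center}\label{sec:center}

The maps
\[
n_a(x)=\frac{x}{1+ax},\qquad a\in\R,
\]
form a subgroup of $G$, with $n_an_{a'}=n_{a+a'}$. Passing from $g$ to $n_ag$ moves the center to $g^{-1}(-1/a)$. We first average the energy over centers lying in one short interval.

\begin{proposition}[Averaging over nearby centers]\label{prop:average}
For every $0<\sigma\le1$ there is $c_1>0$ with the following property. Let $t,w,\rho$ be dyadic, with $t$ sufficiently small and
\[
w\le t^{2k},\qquad\rho\le w^{2k}t^{3k}.
\]
Let $S\subset[0,w]$ have at least $t^{-\sigma}$ points, with at most one in each cell of length $wt$. If $A=g\Lambda\cap[-3,3]$, then for every $\eps>0$,
\[
\frac1{\#S}\sum_{a\in S}E_k(n_aA,\rho)\lesssim_\eps t^{c_1}\rho^{-\theta-\eps}.
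\]
\end{proposition}

\begin{proof}
For dyadic $r$, let $\mathcal X_r=(r[A]_r)^{2k}$ be the set of tuples of left endpoints of $r$-cells meeting $A$. A tuple at a finer scale descends from $\bx\in\mathcal X_r$ if its entries lie in the cells of $\bx$. Put
\[
\Psi_\bx(a)=\Sigma(n_ax_1,\dots,n_ax_{2k}),\qquad
\omega(\bx)=\sup_{0\le a\le w}|\Psi_\bx(a)-\Psi_\bx(0)|\lesssim w.
\]
For $|x|\le4$ and $0\le a\le w$ we have $\partial_xn_a\asymp1$ and $|\partial_a\partial_xn_a|\lesssim1$. Thus, if $\by$ descends from $\bx\in\mathcal X_r$,
\begin{equation}\label{eq:freeze}
|\Psi_\by(a)-\Psi_\bx(a)|\lesssim r,\qquad
\Psi_\by(a)-\Psi_\by(0)=\Psi_\bx(a)-\Psi_\bx(0)+O(rw).
\end{equation}

Say that $\by\in\mathcal X_\rho$ is a solution at $a$ if $|\Psi_\by(a)|\le C_0\rho$. For a large fixed $C_0$, the energy $E_k(n_aA,\rho)$ is bounded by a constant times the number of solutions at $a$. Apply Lemma~\ref{lem:count} and \eqref{eq:window} to pieces of $n_ag\Lambda$. For each $a$, each dyadic $r\ge\rho$ and each $\bx\in\mathcal X_r$, they give
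\begin{equation}\label{eq:descend}
\#\{\text{solutions at $a$ descending from }\bx\}\lesssim\sE(\rho/r).
\end{equation}
We sort the solutions by the size of $\omega(\by)$. Put $H_0=w^{2k}t^k$ and $\ell=t^{2k}$.

\emph{Solutions with $\omega(\by)<H_0$.} For such a solution, $|\Psi_\by|\lesssim H_0$ throughout $[0,w]$. Let $Q_\by(a)=\prod_i(1+ay_i)$, which is comparable to one there. The polynomial $Q_\by\Psi_\by$ has degree less than $2k$ and is $O(H_0)$ on $[0,w]$. All its coefficients are therefore $O(w^{-2k}H_0)=O(t^k)$. The same bound follows for the first $k$ Taylor coefficients of $\Psi_\by$ at zero. Since $n_ay=\sum_{p\ge1}(-a)^{p-1}y^p$, this says that
\[
\Sigma(y_1^p,\dots,y_{2k}^p)=O(t^k)\qquad(1\le p\le k).
\]
By Newton's identities, the coefficients of $\prod_{i\le k}(X-y_i)$ and $\prod_{i>k}(X-y_i)$ differ by $O(t^k)$. Evaluating at $y_j$ with $j>k$ shows that $y_j$ is within $O(t)$ of one of $y_1,\dots,y_k$. Hence these solutions descend from $O(t^{-k\delta})$ tuples of $\mathcal X_t$. By \eqref{eq:descend}, their number at each $a$ is at most a constant times
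\begin{equation}\label{eq:diagonal}
t^{-k\delta}\sE(\rho/t)\lesssim_\eps t^{\theta-k\delta}\rho^{-\theta-\eps}.
\end{equation}

\emph{Solutions with $H\le\omega(\by)<2H$, where $H\ge H_0$ is dyadic.} Notice that $H\ell\ge\rho$. Let $\by$ be such a solution at $a$, and let $\bx\in\mathcal X_H$ and $\bz\in\mathcal X_{H\ell}$ be its ancestors. From \eqref{eq:freeze} and $w\le\ell$ we obtain
\begin{equation}\label{eq:ancestors}
\omega(\bx)\asymp H,\qquad|\Psi_\bx(0)|\lesssim H,\qquad
|\Sigma\bz-\Sigma\bx+\Psi_\bx(a)|\lesssim H\ell.
\end{equation}
By Lemma~\ref{lem:count}, the second condition leaves $O(\sE(H))$ choices of $\bx$. Fix one which also satisfies the first condition. Write $z_i=x_i+H\ell j_i$. Then $j_i$ belongs to
\[
Z_i=[g_i\Lambda\cap[0,1]]_\ell,\qquad g_i=H^{-1}(g-x_i)\in G.
\]
These sets do not depend on $a$. The third condition in \eqref{eq:ancestors} becomes
\begin{equation}\label{eq:shift}
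|\Sigma\mathbf j+u(a)|\lesssim1,\qquad u(a)=\lfloor\Psi_\bx(a)/(H\ell)\rfloor.
\end{equation}

Let $\nu$ be the distribution of $u(a)$ when $a$ is uniform in $S$. It is supported on integers of size $O(1/\ell)$. To bound its atoms, fix $c\in\R$. The polynomial $P=Q_\bx(\Psi_\bx-c)$ has degree at most $2k$, and $\sup_{[0,w]}|P|\gtrsim\omega(\bx)\gtrsim H$. By the Remez inequality, the subset of $[0,w]$ on which $|P|\lesssim H\ell$ has length $O(w\ell^{1/(2k)})=O(wt)$. It is a union of $O(k)$ intervals, so it contains $O(1)$ points of $S$. Consequently, for small $t$,
\[
\max_j\nu(j)\lesssim t^\sigma,\qquad\text{and hence}\qquad\max_j\nu(j)\le\ell^{\sigma/(4k)}.
\]
Let $\eps_1$ be supplied by Proposition~\ref{prop:flat} for the exponent $\frac\sigma{4k}$, and put $F_i=1_{Z_i}^{*k}$. By the inequalities of H\"older and Cauchy--Schwarz, the average number of tuples $\mathbf j$ satisfying \eqref{eq:shift} is at most a constant times
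\[
\int_0^1|\widehat\nu|\prod_{i=1}^{2k}|\widehat{1_{Z_i}}|
\le\prod_{i=1}^{2k}\bigl(\|\nu*F_i\|_2\|F_i\|_2\bigr)^{\frac1{2k}}
\lesssim\ell^{-\theta+\eps_1/4}.
\]
Finally apply \eqref{eq:descend} to each $\bz$. The average number of solutions in this class is at most a constant times
\[
\sE(H)\,\ell^{-\theta+\eps_1/4}\,\sE\bigl(\rho/(H\ell)\bigr)
\lesssim_\eps\ell^{\eps_1/4}\rho^{-\theta-\eps/2}.
\]
There are $O(\log\frac1\rho)$ values of $H$. Together with \eqref{eq:diagonal}, this proves the proposition with $c_1=\min\{\theta-k\delta,\frac{k\eps_1}2\}$, which is positive by \eqref{eq:H}.
\end{proof}

Any large set of centers branches over some range of scales. The averaging estimate therefore limits the size of the set of extremal centers.

\begin{corollary}[Few centers are extremal]\label{cor:few}
For every $0<\sigma\le1$ there are an integer $J\ge1$ and $\eps_2>0$ such that the following holds. Let $t$ be a sufficiently small dyadic scale, and put $h=t^J$ and $\rho=h^{5k}$. For every $g\in G$, the set
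\[
S(g)=\Bigl\{a\in\bigl[-\tfrac1{10},\tfrac1{10}\bigr]:
E_k\bigl(n_a(g\Lambda\cap[-2,2]),\rho\bigr)\ge h^{\eps_2}\rho^{-\theta}\Bigr\}
\]
satisfies $\#[S(g)]_h\le h^{-\sigma}$.
\end{corollary}

\begin{proof}
Take $J\ge\frac{4k}\sigma$. Let $c_1$ be supplied by Proposition~\ref{prop:average} for $\frac\sigma2$, and put $\eps_2=\frac{c_1}{3J}$. Suppose that $\#[S(g)]_h>h^{-\sigma}$. Since $\#[S(g)]_{t^{2k}}\le t^{-2k}$, there is $j$ with $2k\le j<J$ and
\[
\#[S(g)]_{t^{j+1}}\ge t^{-\sigma/2}\,\#[S(g)]_{t^j}.
\]
Put $w=t^j$. Some cell $[a_0,a_0+w)$ then contains at least $t^{-\sigma/2}$ points of $S(g)$ lying in distinct cells of length $wt$. Translate these points by $-a_0$, and replace $g$ by $n_{a_0}g$. We have $n_{a_0}[-2,2]\subset[-3,3]$ and $\rho\le w^{2k}t^{3k}$, so Proposition~\ref{prop:average} applies. With $\eps=\frac{c_1}{15kJ}$ it gives $t^{c_1/3}\lesssim t^{2c_1/3}$, which is false for small $t$.
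\end{proof}

\part{The exchange of endpoints and its consequences}

\section{Extremal sources become extremal centers}\label{sec:exchange}

We now pass from sources to centers. The next lemma shows that magnifications about many different sources are, up to affine maps, views of one common set from many different centers.

\begin{lemma}[Exchanging the endpoints]\label{lem:exchange}
Let $g\in G$ and $0<h\le1$. Let $B$ be a family of at least four $h$-cells, each meeting $g\Lambda\cap[0,1]$. There are $\kappa\in G$, a subfamily $B'$ with $\#B'\gtrsim\#B$, and numbers $a_I\in[-\frac1{10},\frac1{10}]$ for $I\in B'$, with these properties.
\begin{enumerate}[label=(\alph*)]
\item For $I\in B'$ and $0<\rho\le1$,
\[
E_k(g\Lambda\cap I,h\rho)\lesssim E_k\bigl(n_{a_I}(\kappa\Lambda\cap[-2,2]),\rho\bigr).
\]
\item Any interval of length $h$ contains $a_I$ for only $O(1)$ cells $I\in B'$.
\end{enumerate}
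\end{lemma}

\begin{proof}
For $I\in B$ choose $x_I\in g\Lambda\cap I\cap[0,1]$, and put $\zeta_I(x)=(x-x_I)/h$. The set $\zeta_Ig\Lambda$ contains $0$. It also contains a point outside $(-1,1)$, because $\#B\ge4$. Lemma~\ref{lem:compact} provides $\gamma_I\in\Gamma$ with $\zeta_Ig\gamma_I\in\mathcal K$.

Consider the products $bn_a$, where $|a|<\frac1{10}$ and $b(x)=\lambda x+c$ with $|\lambda-1|,|c|<\frac1{10}$. They form an open neighborhood of the identity in $G$. Finitely many right translates of it cover $\mathcal K$. We can therefore choose $\kappa$ and $B'$, with $\#B'\gtrsim\#B$, so that
\begin{equation}\label{eq:factor}
\zeta_Ig\gamma_I=b_In_{a_I}\kappa\qquad(I\in B').
\end{equation}
Since $\gamma_I\Lambda=\Lambda$ and $n_{-a_I}b_I^{-1}[-1,1]\subset[-2,2]$, we have
\[
\zeta_I(g\Lambda\cap I)\subset b_In_{a_I}(\kappa\Lambda\cap[-2,2]).
\]
The affine map $b_I$ changes the energy by a bounded factor. This proves (a).

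For (b), suppose that $|a_I-a_{I'}|\le h$, and let $\alpha(x)=x/h$. We have $\alpha^{-1}n_a\alpha=n_{a/h}$. Hence \eqref{eq:factor} implies
\[
g\gamma_I\gamma_{I'}^{-1}g^{-1}
=(\zeta_I^{-1}b_I\alpha)\;n_{(a_I-a_{I'})/h}\;(\zeta_{I'}^{-1}b_{I'}\alpha)^{-1}.
\]
If $b_I(x)=\lambda x+c$, the first factor is $x\mapsto\lambda x+x_I+hc$. Thus all three factors lie in a fixed compact subset of $G$, and $\gamma_I\gamma_{I'}^{-1}$ moves $g^{-1}\ii$ by a bounded distance. By \eqref{eq:discrete}, a given $I'$ leaves $O(1)$ possibilities for $\gamma_I$.

It remains to recover $I$ from $\gamma_I$. Since $\zeta_Ig\gamma_I\in\mathcal K$, the point $g\gamma_I(\ii)$ lies within a bounded hyperbolic distance of $\zeta_I^{-1}(\ii)=x_I+\ii h$. So $\gamma_I$ determines $x_I$ up to $O(h)$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:H}. Take $J$ and $\eps_2$ from Corollary~\ref{cor:few} with $\sigma=\frac\delta3$. Let $t$ be a small dyadic scale, $h=t^J$ and $\rho=h^{5k}$. By \eqref{eq:theta}, there is $g\in G$ such that $A=g\Lambda\cap[0,1]$ satisfies
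\[
E_k(A,h\rho)\gtrsim(h\rho)^{-\theta}.
\]
Let $B$ be the family of $h$-cells $I$ with
\[
E_k(A\cap I,h\rho)\ge h^{\eps_2/2}\rho^{-\theta}.
\]

We show that $B$ is large. In \eqref{eq:two}, the tuples having an entry outside $B$ contribute at most a constant times
\[
\sE(h)\,\sE(\rho)^{1-\frac1{2k}}\bigl(h^{\eps_2/2}\rho^{-\theta}\bigr)^{\frac1{2k}}
\lesssim_\eps h^{\eps_2/(4k)}(h\rho)^{-\theta-\eps}.
\]
For a sufficiently small fixed $\eps$, this is $o((h\rho)^{-\theta})$ as $t\to0$. There are $O((\#B)^{2k-1})$ tuples of $\mathcal T$ with all entries in $B$, since $2k-1$ entries leave $O(1)$ choices for the last. It follows that
\[
(h\rho)^{-\theta}\lesssim(\#B)^{2k-1}\sE(\rho)\lesssim_\eps(\#B)^{2k-1}\rho^{-\theta-\eps}.
\]
Choose $\eps$ with $5k\eps\le\theta-k\delta$. Then $(\#B)^{2k-1}\gtrsim h^{-k\delta}$, and so $\#B\gtrsim h^{-\delta/2}$.

Apply Lemma~\ref{lem:exchange} to $B$. For small $t$, part (a) shows that $a_I\in S(\kappa)$ for every $I\in B'$. Part (b) then gives
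\[
\#[S(\kappa)]_h\gtrsim h^{-\delta/2}.
\]
Corollary~\ref{cor:few} bounds the left side by $h^{-\delta/3}$, a contradiction for small $t$. Thus \eqref{eq:H} is false. By \eqref{eq:theta} the theorem holds at dyadic scales, and Lemma~\ref{lem:count} extends it to all scales.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
Majorize $1_{[-R,R]}$ by a nonnegative function whose Fourier transform is $O(R)$ and is supported in $[-\frac1R,\frac1R]$. The integral is then at most a constant times $R\,\mu^{2k}\{|\Sigma\bx|\le\frac1R\}$. Each cell of length $\frac1R$ has mass $O(R^{-\delta})$. By Lemma~\ref{lem:count}, the integral is $O(R^{1-2k\delta}E_k(\Lambda,\frac1R))$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{From additive energy to spectral gaps}\label{sec:gap}

Conjugate $\Gamma$ so that $\infty\notin\Lambda$. For $\chi\in C_c^\infty(\R^2\setminus\{x=y\})$ define
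\[
\mathcal B_\chi(h)f(x)=(2\pi h)^{-1/2}\int|x-y|^{2\ii/h}\chi(x,y)f(y)\,dy.
\]

\begin{theorem}[Dyatlov--Zahl, {\cite[Theorem~3]{DZ}}]\label{thm:DZ}
Let $\beta>0$. Suppose that for every $\eps>0$ there is $\varrho\in(0,1)$ such that, for every $\chi$ and every $C_1>0$,
\begin{equation}\label{eq:FUP}
\bigl\|1_{\Lambda(C_1h^\varrho)}\mathcal B_\chi(h)1_{\Lambda(C_1h^\varrho)}\bigr\|_{L^2\to L^2}
=O(h^{\beta-\eps})\qquad\text{as }h\to0.
\end{equation}
Then $M$ has an essential spectral gap of size $\beta$.
\end{theorem}

The statement in \cite{DZ} is on the circle. Stereographic projection changes the kernel by a smooth amplitude and by unimodular factors depending on one variable, so the two forms are equivalent.

We begin with a linear estimate. Its proof is a double application of H\"older's inequality, of the kind used for bilinear exponential sums in \cite{Bou}. Related deductions of uncertainty principles from energy bounds appear in \cite{DZ,DJ,CT}.

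\begin{lemma}[The linear estimate]\label{lem:linear}
Fix $k,l\ge2$ and $K\ge1$. Let $N\ge1$, let $g_1,g_2\in G$, and let $U\subset[0,1]\cap(g_1\Lambda)(\frac1N)$ be measurable. Let $\Xi\subset\R$ have at most $K$ points in any unit interval, and suppose that $\Xi/N$ lies within $\frac KN$ of $g_2\Lambda\cap[-K,K]$. Then, for every $f\in L^2(U)$ and $\eps>0$,
\[
\Bigl(\sum_{\xi\in\Xi}\Bigl|\int_Uf(u)e^{\ii\xi u}\,du\Bigr|^2\Bigr)^{1/2}
\lesssim_\eps N^{-\beta_{k,l}+\eps}\|f\|_2.
\]
\end{lemma}

\begin{proof}
By duality it suffices to bound the $L^2(U)$ norm of $P(u)=\sum_\xi c_\xi e^{\ii\xi u}$ when $\sum|c_\xi|^2=1$. Choose $\phi$ with $|\phi|=1_U$ and $\phi P^k=1_U|P|^k$, and put $\Phi(y)=\int\phi(u)e^{\ii yu}\,du$. Expanding $P^k$ and using the inequalities of Cauchy--Schwarz and H\"older, we get
\[
\int_U|P|^k\le\Bigl(\sum_{\Xi^k}|\Phi(\xi_1+\dots+\xi_k)|^2\Bigr)^{\frac12}
\le(\#\Xi)^{k(\frac12-\frac1l)}\Bigl(\sum_{\Xi^k}|\Phi(\xi_1+\dots+\xi_k)|^l\Bigr)^{\frac1l}.
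\]
Let $r(j)$ count the tuples in $\Xi^k$ whose sum lies in $[j,j+1)$. The last sum is at most
\[
\Bigl(\sum_jr(j)^2\Bigr)^{\frac12}\Bigl(\sum_j\sup_{[j,j+1]}|\Phi^l|^2\Bigr)^{\frac12}.
\]
Lemma~\ref{lem:count} and Theorem~\ref{thm:main} give $\sum r(j)^2\lesssim_\eps N^{2k\delta-t_k+\eps}$. The function $\Phi^l$ is the Fourier transform of $\phi^{*l}$, which is supported in $[0,l]$. The Sobolev inequality on unit intervals and Plancherel's theorem therefore give
\[
\sum_j\sup_{[j,j+1]}|\Phi^l|^2\lesssim\|\phi^{*l}\|_2^2\le\|1_U^{*l}\|_2^2
\lesssim N^{1-2l}E_l(U,\tfrac1N)\lesssim_\eps N^{1-2l+2l\delta-t_l+\eps}.
\]
By Lemma~\ref{lem:cover}, $|U|\lesssim N^{\delta-1}$ and $\#\Xi\lesssim N^\delta$. Also $\|P\|_{L^2(U)}\le|U|^{\frac12-\frac1k}\|P\|_{L^k(U)}$. Apart from $\eps$, the resulting exponent of $N$ is
\[
(\delta-1)\Bigl(\frac12-\frac1k\Bigr)+\delta\Bigl(\frac12-\frac1l\Bigr)
+\frac{2k\delta-t_k+1-2l+2l\delta-t_l}{2kl}=-\beta_{k,l}.\qedhere
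\]
\end{proof}

The two endpoints enter once more. At scale $h^{1/2}$ the phase is linear in each variable. The fine structure near $x$ is tested against $\Lambda$ as seen from $x$, and the same happens with $x$ and $y$ exchanged. Each test gains one factor from Lemma~\ref{lem:linear}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The set $\Lambda(C_1h^\varrho)$ is covered by $O(h^{\varrho-1})$ translates of $\Lambda(h)$. Since $\varrho$ may be chosen close to one, \eqref{eq:FUP} will follow from
\begin{equation}\label{eq:bilinear}
\Bigl|\int f_1\,\mathcal B_\chi(h)f_2\Bigr|\lesssim_\eps h^{\beta_{k,l}-\eps}\|f_1\|_2\|f_2\|_2,
\end{equation}
where $f_i$ is supported in $\Lambda_i(h)$ and $\Lambda_1,\Lambda_2$ are arbitrary translates of $\Lambda$. By a partition of unity, we may assume that $\chi$ is supported in $I_1\times I_2$, with $I_1,I_2$ disjoint compact intervals, and that $f_i$ is supported in $I_i$.

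Put $N=h^{-1/2}$. Let $x_p$ and $y_q$ run through the left endpoints of the cells of length $\frac1N$ meeting $\Lambda_1(h)\cap I_1$ and $\Lambda_2(h)\cap I_2$, respectively. For $u,v\in[0,1)$ put
\[
f_{1,p}(u)=f_1(x_p+u/N),\qquad f_{2,q}(v)=f_2(y_q+v/N),\qquad\xi_{pq}=\frac{2N}{x_p-y_q}.
\]
Taylor's formula gives
\[
\frac2h\log\Bigl|x_p-y_q+\frac{u-v}N\Bigr|
=\frac2h\log|x_p-y_q|+\xi_{pq}(u-v)+R_{pq}(u,v).
\]
Each derivative of $R_{pq}$ is bounded on $[-1,2]^2$, uniformly in $p,q$ and small $h$. After inserting a fixed cutoff, expand in a Fourier series. On $[0,1]^2$ we obtain
\[
e^{\ii R_{pq}(u,v)}\chi\Bigl(x_p+\frac uN,y_q+\frac vN\Bigr)
=\sum_{m,n\in\Z}c_{pq}(m,n)e^{\ii(mu+nv)},\qquad
|c_{pq}(m,n)|\lesssim(1+|m|+|n|)^{-3}.
\]
Hence the left side of \eqref{eq:bilinear} is at most a constant times
\[
\frac1N\sup_{m,n}\sum_{p,q}
\Bigl|\int_0^1f_{1,p}(u)e^{\ii mu}e^{\ii\xi_{pq}u}\,du\Bigr|\,
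\Bigl|\int_0^1f_{2,q}(v)e^{\ii nv}e^{-\ii\xi_{pq}v}\,dv\Bigr|.
\]

Apply the Cauchy--Schwarz inequality in $(p,q)$. For fixed $p$, the function $f_{1,p}$ is supported within $\frac1N$ of $N(\Lambda_1-x_p)$, a M\"obius image of $\Lambda$. The numbers $\xi_{pq}/N$ are bounded and are $\frac cN$-separated for a fixed $c>0$. They lie within $O(\frac1N)$ of the image of $\Lambda_2$ under $y\mapsto2/(x_p-y)$, which belongs to $G$. Lemma~\ref{lem:linear} therefore bounds the sum over $q$ of the squares of the first integrals by a constant times $N^{-2\beta_{k,l}+2\eps}\|f_{1,p}\|_2^2$.

For fixed $q$, the same argument applies to the second integrals, with the map $x\mapsto2/(y_q-x)$. Finally,
\[
\sum_p\|f_{1,p}\|_2^2=N\|f_1\|_2^2,\qquad\sum_q\|f_{2,q}\|_2^2=N\|f_2\|_2^2.
\]
The total is $O(N^{-2\beta_{k,l}+2\eps}\|f_1\|_2\|f_2\|_2)$. This is \eqref{eq:bilinear}, and Theorem~\ref{thm:DZ} completes the proof.
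\end{proof}

\section{What is sharp and what remains open}

By \eqref{eq:lower}, the exponent in Theorem~\ref{thm:main} cannot be lowered. The argument is by contradiction and says nothing about the growth of the constant as $\eps\to0$. The group is used in an essential way in Lemma~\ref{lem:exchange}. For an affine self-similar set, different magnifications do not produce different centers, and the conclusion can fail. For example, the middle-third Cantor set has $E_2\asymp6^n$ at scale $3^{-n}$, whereas the bound of Theorem~\ref{thm:main} would be $(16/3)^n3^{\eps n}$.

Theorem~\ref{thm:gap} does not prove the Jakobson--Naud conjecture. At $\delta=\frac12$ it gives half of the conjectured gap, and for $\delta\ge\frac58$ it gives no positive gap. Since the energies are now optimal, further progress requires either other information about $\Lambda$ or a better use of them than Lemma~\ref{lem:linear}.

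\begin{question}
For $\frac58\le\delta<1$, is there a positive essential spectral gap depending only on $\delta$?
\end{question}

\begin{question}
Does Corollary~\ref{cor:moments} hold with $2k$ replaced by an arbitrary real exponent $p\ge2$, and $k\delta$ by $\frac{p\delta}2$?
\end{question}

\begin{question}
What is the optimal additive energy of the limit set of a Zariski dense convex co-compact group in higher dimensions?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bor} D.~Borthwick, \emph{Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.

\bibitem{Bou} J.~Bourgain, \emph{More on the sum-product phenomenon in prime fields and its applications}, Int. J. Number Theory \textbf{1} (2005), 1--32.

\bibitem{BD1} J.~Bourgain and S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017), 744--771.

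\bibitem{BD2} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018), 825--867.

\bibitem{CT} L.~Cladek and T.~Tao, \emph{Additive energy of regular measures in one and higher dimensions, and the fractal uncertainty principle}, Ars Inven. Anal. (2021).

\bibitem{D} S.~Dyatlov, \emph{An introduction to fractal uncertainty principle}, J. Math. Phys. \textbf{60} (2019), 081505.

\bibitem{DJ} S.~Dyatlov and L.~Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. \textbf{354} (2017), 269--316.

\bibitem{DZ} S.~Dyatlov and J.~Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012), 1001--1059.

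\bibitem{IY} A.~Iosevich and A.~Yavicoli, \emph{Improved dimension bounds for Falconer's distance problem in the plane}, arXiv:2610.05500, 2026.

\bibitem{JN} D.~Jakobson and F.~Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012), 352--368.

\bibitem{Mo} C.~G.~Moreira, \emph{Geometric properties of images of cartesian products of regular Cantor sets by differentiable real maps}, Math. Z. \textbf{303} (2023).

\bibitem{N} F.~Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 116--153.

\bibitem{NPS} F.~Nazarov, Y.~Peres and P.~Shmerkin, \emph{Convolutions of Cantor measures without resonance}, Israel J. Math. \textbf{187} (2012), 93--116.

\bibitem{P} S.~J.~Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976), 241--273.

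\bibitem{Sh} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem{Su} D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES \textbf{50} (1979), 171--202.

\end{thebibliography}

\end{document}
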